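\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\title[Linear decay around a vortex without symmetry]{Sharp decay for the Gross-Pitaevskii equation linearized around a vortex, without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the planar Gross-Pitaevskii equation linearized around the vortex of degree one, for arbitrary integrable data. Up to a displacement of the vortex, solutions satisfy an $L^1\to L^\infty$ estimate with rate $t^{-1}+t^{-2/3}$. We compute the leading term as $t\to\infty$. It shows that this rate is sharp, and that faster decay occurs exactly when three conserved quantities vanish. Decay was previously known for equivariant data in weighted $L^2$ spaces. The proof excludes embedded eigenvalues in every angular harmonic, and sums the harmonics by comparison with an Aharonov-Bohm operator whose flux depends on the frequency.
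\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Gross-Pitaevskii equation and the vortex of degree one}
The equation
\[
i\partial_t\Psi+\Delta\Psi+(1-|\Psi|^2)\Psi=0,\qquad x=r(\cos\theta,\sin\theta)\in\R^2,
\]
is a basic model of superfluidity. It has a stationary solution $V=\rho(r)e^{i\theta}$, where $\rho$ increases from $0$ to $1$. This vortex is orbitally stable \cite{GPS}, and its asymptotic stability is an open problem. We prove asymptotic stability for the linearized equation, with no symmetry assumption on the perturbation.

\subsection{The linearized operator}
Setting $\Psi=V+w$ and keeping the linear terms gives
\begin{equation}\label{lin}
i\partial_tw=-\Delta w+(2\rho^2-1)w+V^2\overline w,\qquad w(0)=w_0.
\end{equation}
The vector $W=(w,\overline w)$ solves $i\partial_tW=\cH W$, where
\[
\cH=\sigma_3\cL,\qquad \cL=-\Delta+2\rho^2-1+\begin{pmatrix}0&V^2\\ \overline V^2&0\end{pmatrix}.
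\]
The flow is defined on every $H^s$, hence for data in $L^1\subset H^{-2}$. The stationary solutions $iV,\partial_1V,\partial_2V$ correspond to the conserved quantities
\[
M=\operatorname{Re}\int w_0\overline V\dd x,\qquad X=\frac1\pi\im\int w_0\,\big(-\overline{\partial_2V},\overline{\partial_1V}\big)\dd x\in\R^2.
\]
The vector $X$ measures a displacement: $w_0=Y\cdot\nabla V$ gives $X=Y$.

We expand $W=\sum_{m\in\mathbb Z}e^{i\theta(m+\sigma_3)}W_m(r)$. On the $m$-th harmonic, $\cL$ acts by
\begin{equation}\label{Lm}
\cL_m=-\Delta_r+\frac{(m+\sigma_3)^2}{r^2}+1+\sigma_1-q(2+\sigma_1),\qquad q=1-\rho^2.
\end{equation}
Equivariant perturbations are those with $m=0$. Three difficulties appear beyond this class.
\begin{itemize}
\item The term $2m\sigma_3/r^2$ destroys the sign structure which rules out embedded eigenvalues when $m=0$.
\item Translations produce resonances for $m=\pm1$, and they carry a part of the solution which does not decay.
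\item After summation over $m$, the term $2m\sigma_3/r^2$ is a first order operator with coefficients of size $1/r$. It is a long range perturbation.
\end{itemize}

\subsection{Earlier work}
The closest result is due to Collot, Germain and Pacherie \cite{CGP}. They construct the distorted Fourier transform for $m=0$. For equivariant data they obtain the rate $t^{-2/3}$ in $L^\infty$ if $\la x\ra^{1+\epsilon}w_0\in L^2$, and the rate $t^{-1}$ if $\la x\ra^{2+\epsilon}w_0\in L^2$ and $M=0$, together with $L^2$ bounds. L\"uhrmann, Schlag and Shahshahani \cite{LSS} analyze the resolvent at small energies and the growth of the $L^2$ norm, also for $m=0$. We know of no earlier decay estimate for \eqref{lin} outside this class. For spectral stability see \cite{WX}, for the linearization around $1$ see \cite{GNT}, and for vortices in relativistic models see \cite{PP,LPPSS}.

Several of our tools come from earlier work. The first step in the exclusion of embedded eigenvalues is a version of the sign argument of \cite{CGP,CGP2}. The analogy between the scattering of sound by a vortex and the Aharonov-Bohm effect is classical in physics \cite{Sonin}. The summation of Aharonov-Bohm partial waves in the appendix follows \cite{GYZZ}; the dispersive estimate for that operator goes back to \cite{FFFP}. Measuring resolvents in a Wiener algebra is an idea of \cite{GS,BG}; see also \cite{Schlag} for Born series in dimension two.

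\subsection{Main results}
\subsubsection{Decay}
Let $e_\theta=(-\sin\theta,\cos\theta)$ and
\[
\mathcal A(\sigma)=(2\sqrt2\,\pi)^{-1/2}\int_0^\infty\sin\Big(\frac{\eta^3}{2\sqrt2}-\sigma\eta+\frac\pi4\Big)\frac{\dd\eta}{\sqrt\eta}.
\]
This function is continuous and bounded, and $\mathcal A(0)>0$.

\begin{thm}[Decay estimates for general data]\label{main}
Let $w_0\in L^1(\R^2)$, let $w$ solve \eqref{lin}, and let $t>0$.
\begin{itemize}
\item[(i)] \emph{Dispersive estimate.}
\[
\|w(t)-X\cdot\nabla V\|_{L^\infty}\lesssim\big(t^{-1}+t^{-2/3}\big)\|w_0\|_{L^1}.
\]
\item[(ii)] \emph{Improved estimate.}
\[
\|w(t)-X\cdot\nabla V\|_{L^\infty}\lesssim t^{-1}\|\la x\ra w_0\|_{L^1}+t^{-2/3}\big(|M|+|X|\big).
\]
\item[(iii)] \emph{Asymptotics.} As $t\to\infty$, uniformly in $x$,
\[
w(t,x)=X\cdot\nabla V+\frac{ie^{i\theta}}{t^{2/3}}\Big(X\cdot e_\theta-\frac M{\sqrt2\,\pi}\Big)\mathcal A\Big(\frac{r-\sqrt2\,t}{t^{1/3}}\Big)+o(t^{-2/3}).
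\]
\item[(iv)] \emph{$L^2$ estimate.}
\[
\|w(t)\|_{L^2}\lesssim\|w_0\|_{L^2}+\big(|M|+|X|\big)\sqrt{\ln(2+t)}+\int\sqrt{\ln(2+\min(t,|x|))}\,|w_0|\dd x.
\]
\end{itemize}
\end{thm}

\begin{rem}\leavevmode
\begin{itemize}
\item For equivariant data $X=0$, and the Cauchy-Schwarz inequality gives back every estimate of \cite[Theorem 1.1]{CGP}. The $L^1$ norms and (iii) are new in that class too.
\item By (iii),
\[
t^{2/3}\|w(t)-X\cdot\nabla V\|_{L^\infty}\longrightarrow\|\mathcal A\|_{L^\infty}\Big(|X|+\frac{|M|}{\sqrt2\,\pi}\Big).
\]
So the rate $t^{-2/3}$ is attained unless $M=0$ and $X=0$. Also, $M$ is not controlled by $\|\la x\ra w_0\|_{L^2}$, so the $t^{-2/3}$ estimate of \cite{CGP} fails for $\epsilon=0$. The sharpness and this failure were both anticipated there.
\item We make no claim about the nonlinear problem, nor about vortices of higher degree.
\end{itemize}
\end{rem}

\subsubsection{Scattering for the operator $\cH$}

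\begin{thm}[Absence of eigenvalues]\label{noeig}
The operator $\cH$ has no eigenvalue on $L^2(\R^2;\C^2)$.
\end{thm}

Let $T(\lambda)=\cL_m-\lambda\sigma_3$ and $\lambda=\xi\sqrt{2+\xi^2}$. The next two theorems use the notations of Section \ref{notations}. In particular $k$ is a dyadic number, $Z_m$ is the zero mode, and a $k$-wave with offset $d$ behaves like $e^{i\xi d}\la\xi d\ra^{-1/2}$ for $\xi\sim k$.

\begin{thm}[Generalized eigenfunctions in one harmonic]\label{fixed}
Let $m\in\mathbb Z$. For $\lambda>0$, the bounded solutions of $T(\lambda)\psi=0$ are the multiples of a function $\psi_m(\xi,r)$, real up to a phase, such that
\[
\psi_m=(2\pi\xi r)^{-1/2}\big(e^{-i\xi r}+Se^{i\xi r}\big)e_o+O(r^{-3/2})\quad\text{as }r\to\infty,\qquad|S(\xi)|=1.
\]
The following hold, with constants depending only on $m$.
\begin{itemize}
\item[(i)] \emph{Limiting absorption.} Let $F\in C_c^\infty(0,\infty)$. For $z$ near $(0,\infty)$ with $\im z>0$, the equation $T(z)\phi=F$ has a regular, exponentially decaying solution. As $z\to\lambda$, locally uniformly in $\lambda>0$, the number $\la\phi,F\ra$ tends to a limit with imaginary part $\frac\pi2|\la F,\psi_m\ra|^2$.
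\item[(ii)] \emph{Oscillations.} For all $k$ and $r$, $\psi_m(\cdot,r)$ is a sum of two $k$-waves with offsets $\pm r$.
\item[(iii)] \emph{Low frequencies.} There is a scalar function $\gamma_m(\xi)$ such that, for $k\le1$, $\gamma_m$ is a $k$-wave with offset $0$, and $(\psi_m-\gamma_mZ_m)/(k\la r\ra)$ is a sum of three $k$-waves with offsets $0,\pm r$.
\item[(iv)] \emph{Zero frequency limit.} Let $|m|\le1$, $c_0=1$ and $c_{\pm1}=-1/\sqrt2$. As $\xi\to0$ and $\xi r\to\infty$, in the coordinates $(a,b)$,
\[
\overline{\gamma_m}\,\psi_m=c_mJ_{|m|}(\xi r)\,(0,1)+o\big((\xi r)^{-1/2}\big).
\]
\end{itemize}
\end{thm}

\begin{thm}[The sum of the high harmonics]\label{high}
There is an integer $N\ge4$ with the following property. For every $k$ there is a matrix kernel $E_k(\xi;r,r',\theta)$ whose $m$-th Fourier coefficient in $\theta$ is $\psi_m(\xi,r)\psi_m(\xi,r')^*$ whenever $|m|\ge N$ and $\xi\in[k/2,2k]$. It satisfies, uniformly in $r,r',\theta$:
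\begin{itemize}
\item[(i)] If $k\le1$, then $\|E_k(k\,\cdot)\|_{1/2}\lesssim\min(1,kr)^{3/2}\min(1,kr')^{3/2}$.
\item[(ii)] If $k>1$, then $E_k=E_k^0+E_k^1$ with $\|E_k^1(k\,\cdot)\|_{1/2}\lesssim k^{-1/8}$. The term $E_k^0$ is an integral over $d$ of $k$-waves with offset $d$, against a measure of bounded mass which does not depend on $k$.
\end{itemize}
\end{thm}

\subsubsection{Distorted Fourier transform}
We also view $\psi_m$ as a function of $\lambda$, and extend it by $\psi_m(-\lambda)=\sigma_1\psi_{-m}(\lambda)$. A \emph{test function} is a function $f$ with finitely many harmonics $f_m$, all in $C_c^\infty(0,\infty)$. We set
\[
\widetilde f_m(\lambda)=\la\sigma_3f_m,\psi_m(\lambda)\ra,\qquad P_m=\la\sigma_3f_m,Z_m\ra.
\]

\begin{thm}[Formula for the group]\label{group}
If $f$ is a test function, then
\begin{equation}\label{formula}
(e^{-it\cH}f)_m=-mP_mZ_m+\frac12\int_\R e^{-it\lambda}\widetilde f_m(\lambda)\psi_m(\lambda)\operatorname{sign}\lambda\dd\lambda.
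\end{equation}
\end{thm}

\subsection{Organization of the paper}
\textit{Section \ref{notations}} fixes the notations.

\textit{Section \ref{spectrum}} proves Theorem \ref{noeig}.

\textit{Sections \ref{resolution} and \ref{estimates}} deduce Theorems \ref{group} and \ref{main} from the description of the generalized eigenfunctions.

\textit{Sections \ref{jost} and \ref{zero}} prove Theorem \ref{fixed} by ODE methods.

\textit{Section \ref{large}} proves Theorem \ref{high} by a Born series which converges at all frequencies.

\textit{Appendix \ref{bessel}} contains the required facts on Bessel functions.

\section{Notations}\label{notations}

\noindent\underline{General.} We write $A\lesssim B$ for $A\le CB$, and set $\la x\ra=\sqrt{1+|x|^2}$, $\Delta_r=\partial_r^2+r^{-1}\partial_r$,
\[
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
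For functions of $r$, $\la f,g\ra=\int_0^\infty f\cdot\overline g\,r\dd r$; on $\R^2$ the bracket is the $L^2$ product. A function $\phi(r)$ in the $m$-th harmonic is \emph{regular} if $e^{i\theta(m+\sigma_3)}\phi$ is $H^2$ near the origin. If $T(\lambda)\phi$ is bounded, this just means that $\phi$ is bounded near $0$.

The smooth nonincreasing function $\chi$ equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. We put $\vartheta=1-\chi$ and $\chi_0(\eta)=\chi(\eta)-\chi(2\eta)$. The letter $k$ always denotes an element of $2^{\mathbb Z}$.

\step{Amplitude and phase.} For $\phi=(u,v)$ let $a=(u+v)/\sqrt2$ and $b=(u-v)/\sqrt2$. We also write $\phi_a,\phi_b$ for these components. In these coordinates $\sigma_3$ exchanges $a$ and $b$, and $\sigma_1=\operatorname{diag}(1,-1)$. The equation $T(\lambda)\phi=F$ reads
\begin{equation}\label{ab}
(A_m+2\rho^2)a+\Big(\frac{2m}{r^2}-\lambda\Big)b=F_a,\qquad A_mb+\Big(\frac{2m}{r^2}-\lambda\Big)a=F_b,
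\end{equation}
where $A_m=-\Delta_r+(m^2+1)r^{-2}-q$. In the same coordinates, the zero modes are
\[
Z_0=(0,\rho),\qquad Z_{\pm1}=(\rho',\mp\rho/r),\qquad Z_m=0\ \text{ for }|m|\ge2.
\]
Note that $\la\sigma_3Z_m,Z_m\ra=-2m\int_0^\infty\rho\rho'\dd r=-m$ for $m=\pm1$.

\step{Open and closed channels.} For $\lambda>0$ let
\[
\xi^2=\la\lambda\ra-1,\quad\kappa^2=\la\lambda\ra+1,\quad\alpha=\frac\lambda{\la\lambda\ra}=\sin2\varphi,\quad\beta=\frac1{\la\lambda\ra}=\cos2\varphi,\quad0<\varphi<\frac\pi4.
\]
In the coordinates $(a,b)$, let $e_o=(\sin\varphi,\cos\varphi)$ and $e_c=(\cos\varphi,-\sin\varphi)$. These are eigenvectors of $1+\sigma_1-\lambda\sigma_3$, with eigenvalues $-\xi^2$ and $\kappa^2$. On the components $(p,s)$ of $\phi=pe_o+se_c$,
\begin{equation}\label{ps}
T(\lambda)=\operatorname{diag}\Big(-\Delta_r+\frac{(m+\alpha)^2}{r^2}-\xi^2,\ -\Delta_r+\frac{m^2}{r^2}+\kappa^2\Big)+\mathcal V,
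\end{equation}
where
\[
\mathcal V_{11}=\frac{\beta^2}{r^2}-(2-\beta)q,\quad\mathcal V_{12}=\mathcal V_{21}=\frac{2m\beta}{r^2}-\alpha q,\quad\mathcal V_{22}=\frac{1-2m\alpha}{r^2}-(2+\beta)q.
\]

\step{Waves.} A \emph{$k$-wave with offset $d\in\R$} is a function $e^{i\xi d}\mathsf a(\xi)$ on $[k/2,2k]$ such that
\[
|(\xi\partial_\xi)^j\mathsf a|\lesssim\la kd\ra^{-1/2},\qquad j=0,1,2.
\]
A product of $k$-waves with offsets $d,d'$ is a $k$-wave with offset $d+d'$. The function $J_0(\xi d)$ is a sum of two $k$-waves with offsets $\pm d$.

\step{Wiener norms.} For $g(\eta)=\int e^{i\eta\tau}\widehat g(\tau)\dd\tau$ and $\ell\in\{0,\frac12\}$, let $\|g\|_\ell=\int\la\tau\ra^\ell|\widehat g|\dd\tau$. Then
\begin{equation}\label{algebra}
\|fg\|_0\le\|f\|_0\|g\|_0,\qquad\|fg\|_{1/2}\lesssim\|f\|_{1/2}\|g\|_0+\|f\|_0\|g\|_{1/2}.
\end{equation}
If $\mathsf a$ is supported in $[\frac14,4]$, then $\|e^{i\eta d}\mathsf a\|_\ell\lesssim\la d\ra^\ell\|\mathsf a\|_{C^2}$.

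\section{Generalities and spectrum}\label{spectrum}

We use two known results.

\begin{lem}[\cite{HH}, see {\cite[Lemma 3.1]{CGP}}]
The vortex $V$ is smooth, $\rho'>0$, and $A_0\rho=0$. Moreover $q=r^{-2}+O(r^{-4})$ at infinity, and $|\partial_r^jq|\lesssim_j\la r\ra^{-2-j}$.
\end{lem}

\begin{prop}[\cite{Mir,PR,dPFK}]\label{nondeg}
The form $Q(f,g)=\la\cL f,g\ra$ is nonnegative on $H^1(\R^2;\C^2)$. The bounded solutions of $\cL f=0$ are spanned by the vectors $(w,\overline w)$ with $w=iV,\partial_1V,\partial_2V$. Equivalently, the bounded solutions of $\cL_m\phi=0$ are the multiples of $Z_m$.
\end{prop}

No nonzero $Z_m$ lies in $L^2$. Hence $\cL$ is injective on $L^2$, and $Q$ is positive definite on $H^1$.

For $\lambda>0$, the function $r^{1/2}\phi$ solves a constant coefficient system perturbed by $O(r^{-2})$. By Levinson's theorem \cite[Chapter 3]{CL}, the equation $T(\lambda)\phi=0$ has a basis of solutions asymptotic to $r^{-1/2}e^{\pm i\xi r}e_o$ and $r^{-1/2}e^{\pm\kappa r}e_c$. We call $\phi_c$ the exponentially decaying one, which is real. The regular solutions form a plane.

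\begin{proof}[Proof of Theorem \ref{noeig}]
If $\cH f=zf$ with $f\ne0$, then $0<Q(f,f)=z\la\sigma_3f,f\ra$, so $z$ is real and nonzero. Since $\sigma_1\cL_m\sigma_1=\cL_{-m}$, we may assume $z=\lambda>0$. It remains to show that $\phi_c=(a,b)$ is never regular. Let $r_*=\sqrt{2\max(m,0)/\lambda}$.

\step{Step 1: $a>0>b$ on $(r_*,\infty)$.} This holds for large $r$, by the form of $e_c$. Suppose that $ab$ has a last zero $r_1>r_*$. On $(r_1,\infty)$ we have $2m/r^2-\lambda<0$, so \eqref{ab} gives
\[
a\,(A_m+2\rho^2)a<0,\qquad b\,A_mb<0.
\]
One of $a,b$ vanishes at $r_1$. Integrating the corresponding inequality over $(r_1,\infty)$ contradicts $A_m\ge A_0\ge0$. The last inequality holds because $A_0\rho=0$ and $\rho>0$.

\step{Step 2: a test function with negative energy.} The density of the form of $\cL_m$ is
\[
\mathcal Q(a,b)=a'^2+b'^2+\frac{(m^2+1)(a^2+b^2)+4mab}{r^2}+(2\rho^2-q)a^2-qb^2.
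\]
If $\phi_c$ is regular, then $\int(\mathcal Q(a,b)-2\lambda ab)\,r\dd r=0$. We claim that
\[
\Big(\frac{2m}{r^2}-\lambda\Big)ab\ge-\frac{2|m|}{r^2}|ab|,
\]
with strict inequality for $r>r_*$. Indeed, for $r>r_*$ the left side is positive by Step 1, and for $r<r_*$ we have $0<2m/r^2-\lambda<2m/r^2$.

Let $\phi^\sharp=(|a|,-|b|)$ if $m\ge0$, and $\phi^\sharp=(|a|,|b|)$ otherwise. It belongs to the form domain, since its centrifugal term is nonnegative and at most that of $\phi_c$. The claim gives $\int\mathcal Q(\phi^\sharp)\,r\dd r<0$, which contradicts Proposition \ref{nondeg}.
\end{proof}

\section{Spectral resolution of $\cH$}\label{resolution}

We prove Theorem \ref{group}, assuming Theorem \ref{fixed}. The group $e^{-it\cH}$ is strongly continuous on $H^1$ and preserves $Q$. It therefore extends to a unitary group on the completion $\mathcal E$ of $H^1$ for $Q$. Its self-adjoint generator $\widehat\cH$ agrees with $\cH$ on $H^3$. Let $\mu_{f,g}$ be the spectral measures of $\widehat\cH$, and $\mu_f=\mu_{f,f}$. For $f,g\in H^1$,
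\begin{equation}\label{dt}
i\partial_t\la e^{-it\cH}f,\sigma_3g\ra=Q(e^{-it\cH}f,g)=\int e^{-it\lambda}\dd\mu_{f,g}.
\end{equation}

\step{Step 1: there is no atom at zero.} Let $h\in\ker\widehat\cH$. There is $u\in H^{-1}$ with $Q(h,g)=\la u,g\ra$ for all $g\in H^1$. Since $Q(h,\cH g)=0$ for $g\in H^3$, we get $\cL\sigma_3u=0$. By ellipticity $u\in L^2$, so $u=0$ and $h=0$.

\step{Step 2: the spectral density.} Let $f$ be a test function with a single harmonic. Let $\phi$ be given by Theorem \ref{fixed}(i) with $F=\sigma_3f_m$. As a function on $\R^2$, it lies in $H^3$ and equals $(\widehat\cH-z)^{-1}f$. Hence
\[
\frac1{2\pi}\int\frac{\dd\mu_f(\lambda)}{\lambda-z}=\la\sigma_3f_m,f_m\ra+z\la\phi,F\ra.
\]
Stieltjes inversion gives $\mu_f$ on $(0,\infty)$. Conjugation by $\sigma_1$, followed by complex conjugation, gives it on $(-\infty,0)$. Distinct harmonics are orthogonal, so for all test functions
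\begin{equation}\label{density}
\dd\mu_{f,g}=\pi|\lambda|\sum_m\widetilde f_m\overline{\widetilde g_m}\dd\lambda.
\end{equation}

\step{Step 3: integration in time.} Theorem \ref{fixed}(ii) gives $|\psi_m|\lesssim\la\xi r\ra^{-1/2}$. Moreover $\widetilde f_m$ is bounded and decays rapidly, since $\lambda^n\widetilde f_m$ is the transform of $\cH^nf$. So the integral in \eqref{formula} converges absolutely, is bounded, and solves the linearized equation. By \eqref{dt} and \eqref{density}, its difference with $(e^{-it\cH}f)_m$ does not depend on $t$. By Proposition \ref{nondeg}, this difference equals $cZ_m$ for a constant $c$.

If $m=0$, letting $r\to\infty$ at $t=0$ gives $c=0$. If $m=\pm1$, we pair the identity at $t=0$ with $\sigma_3\chi(r/R)Z_m$. The function $g_R(\lambda)=\la\sigma_3\psi_m,\chi(r/R)Z_m\ra$ satisfies
\[
|g_R|\lesssim R,\qquad|\lambda g_R|=\big|\la\psi_m,[\cL_m,\chi(r/R)]Z_m\ra\big|\lesssim R^{-1}.
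\]
Hence $\int|\widetilde f_mg_R|\dd\lambda\lesssim R^{-1}\ln R\to0$. This leaves $P_m=c\la\sigma_3Z_m,Z_m\ra=-mc$, and Theorem \ref{group} is proved. \qed

\medskip
Now let $f=(w_0,\overline{w_0})$. The stationary term in \eqref{formula} is the combination of $Z_{\pm1}$ which has the same products with $\sigma_3Z_{\pm1}$ as $f$. It is therefore the vector associated with $X\cdot\nabla V$. Comparing $b$-components, and computing $P_0$ directly, we find
\begin{equation}\label{Pm}
P_1e^{i\theta}+P_{-1}e^{-i\theta}=\sqrt2\,i\,X\cdot e_\theta,\qquad P_0=\frac M{\sqrt2\,\pi}.
\end{equation}

\section{Estimates on the evolution group}\label{estimates}

This section proves Theorem \ref{main}, assuming Theorems \ref{fixed} and \ref{high}. By density, it suffices to treat test functions $f=(w_0,\overline{w_0})$. For (iii), this reduction uses (i).

\subsection{A model oscillatory integral}
Let
\[
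\mathcal I_k(g)=\int e^{-it\lambda(\xi)}g(\xi)\chi_0(\xi/k)\lambda'(\xi)\dd\xi.
\]

\begin{lem}\label{osc}
Let $g_k$ be $k$-waves with a common offset $d$. Uniformly in $d$,
\begin{gather}
\sum_k\min(1,k)\,|\mathcal I_k(g_k)|\lesssim t^{-1},\label{osc1}\\
|\mathcal I_k(g_k)|\lesssim\min\big(k^{1/2}t^{-1/2},(kt)^{-1}\big)\qquad\text{for }k\le1.\label{osc2}
\end{gather}
There is also $c_*\in(0,1)$ such that $|\mathcal I_k(g_k)|\lesssim k\la kt\ra^{-2}$ if $k\le1$ and $|d|\le c_*t$.
\end{lem}

\begin{proof}
We have $\lambda'\sim\la\xi\ra$, $\lambda''\sim\xi/\la\xi\ra$ and $|\lambda'''|\lesssim\la\xi\ra^{-1}$. Write
\[
\mathcal I_k=k\la k\ra\int_{1/2}^2e^{i\Phi}h\dd\eta,\qquad\Phi=kd\eta-t\lambda(k\eta),\qquad\|h\|_{C^2}\lesssim\la kd\ra^{-1/2}.
\]
Let $\mathsf T=tk\la k\ra$ and $\mathsf B=tk^3/\la k\ra\le\mathsf T$. Then $|\Phi''|\sim\mathsf B$ and $|\Phi'''|\lesssim\mathsf B$.

\step{Case 1: $k|d|\le c_*\mathsf T$.} For $c_*$ small, $|\Phi'|\gtrsim\mathsf T$. Two integrations by parts give $|\mathcal I_k|\lesssim k\la k\ra\la\mathsf T\ra^{-2}$. These $k$ contribute at most $t^{-1}\sum_k\mathsf T\la\mathsf T\ra^{-2}\lesssim t^{-1}$ to \eqref{osc1}.

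\step{Case 2: $k|d|>c_*\mathsf T$.} Now $\|h\|_{C^2}\lesssim\la\mathsf T\ra^{-1/2}$, and $\min(1,k)k\la k\ra\mathsf T^{-1/2}\sim t^{-1}\mathsf B^{1/2}$. Van der Corput's lemma gains a factor $\la\mathsf B\ra^{-1/2}$. If $d/t\notin\lambda'([k/4,4k])$, then $|\Phi'|\gtrsim\mathsf B$ and the gain is $\la\mathsf B\ra^{-1}$. This covers all but five values of $k$. Since $\sum_k\mathsf B^{1/2}\la\mathsf B\ra^{-1}\lesssim1$, we obtain \eqref{osc1}.

\medskip
In both cases $|\mathcal I_k|\lesssim k\la kt\ra^{-1/2}$ for $k\le1$. Together with \eqref{osc1}, this gives \eqref{osc2}.
\end{proof}

The right side of \eqref{osc2} has sum $O(t^{-2/3})$ over $k\le1$. Furthermore, $\la\tau\ra^{-1/2}e^{i\tau\xi/k}$ is a $k$-wave with offset $\tau/k$. By superposition, any function $g$ satisfies
\begin{equation}\label{osc3}
|\mathcal I_k(g)|\lesssim\|g(k\,\cdot)\|_{1/2}\times\begin{cases}t^{-1}&\text{if }k>1,\\ \min(k^{1/2}t^{-1/2},(kt)^{-1})&\text{if }k\le1.\end{cases}
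\end{equation}

\subsection{Pointwise decay: proof of (i) and (ii)}
We estimate the part $\lambda>0$ of the integral in \eqref{formula}; the part $\lambda<0$ is symmetric. The projections onto each harmonic, and onto $\{|m|\ge N\}$, are bounded on $L^1$ and on $\la x\ra^{-1}L^1$.

\step{Case 1: $|m|<N$.} The kernel is $\frac12\sum_k\mathcal I_k(\psi_m(r)\psi_m(r')^*)\sigma_3$. By Theorem \ref{fixed}(ii), the integrand is a sum of $k$-waves with offsets $\pm r\pm r'$. So the terms $k>1$ add up to $O(t^{-1})$, and the terms $k\le1$ to $O(t^{-2/3})$.

For (ii), we split $\psi_m(r')$ by Theorem \ref{fixed}(iii) when $k\le1$. The remainder carries a factor $k\la r'\ra$, so it contributes $O(t^{-1}\la r'\ra)$ to the kernel by \eqref{osc1}. The other part contributes
\begin{equation}\label{leading}
\frac12P_m\sum_{k\le1}\mathcal I_k\big(\overline{\gamma_m}\psi_m(r)\big)
\end{equation}
to the solution. This is $O(t^{-2/3}(|M|+|X|))$ by \eqref{Pm}.

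\step{Case 2: $|m|\ge N$.} Up to a constant and the unitary factors $e^{i\theta\sigma_3}$, $e^{-i\theta'\sigma_3}$, the kernel is $\sum_k\mathcal I_k(E_k(r,r',\theta-\theta'))\sigma_3$. The terms $k>1$ add up to $O(t^{-1})$: use \eqref{osc1} for $E_k^0$ and \eqref{osc3} for $E_k^1$. By \eqref{osc3}, the sum over $k\le1$ is $O(t^{-2/3})$. It is also bounded by
\[
\sum_k(kt)^{-1}\min(1,kr')^{3/2}\lesssim t^{-1}r'.
\]
This proves (i) and (ii).

\subsection{Asymptotics: proof of (iii)}
For a test function, all contributions are $O(t^{-1})$ except \eqref{leading} and its counterpart for $\lambda<0$. Let $\zeta_\epsilon(\eta)=\chi(\epsilon\eta)-\chi(2\eta/\epsilon)$ with $\epsilon$ small. By \eqref{osc2}, inserting $\zeta_\epsilon(t^{1/3}\xi)$ in these integrals changes them by $O(\epsilon^{1/2}t^{-2/3})$.

Let $\mathcal A_\epsilon$ be defined like $\mathcal A$, with $\zeta_\epsilon(\eta)$ inserted. By van der Corput's lemma, a block $\eta\sim2^j$ contributes $O(\min(2^{j/2},2^{-j}))$ to $\mathcal A$. Hence $\|\mathcal A-\mathcal A_\epsilon\|_{L^\infty}\lesssim\epsilon^{1/2}$. Also $\mathcal A_\epsilon(\sigma)\to0$ as $|\sigma|\to\infty$. We fix $\epsilon$, let $t\to\infty$, and write $r=\sqrt2\,t+\sigma t^{1/3}$.

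If $r\le c_*t$, the truncated integrals are $o(t^{-2/3})$ by the last part of Lemma \ref{osc}, and $\mathcal A_\epsilon(\sigma)=o(1)$.

If $r\ge c_*t$, then $\int\zeta_\epsilon(t^{1/3}\xi)(\xi r)^{-1/2}\dd\xi\lesssim_\epsilon t^{-2/3}$. So the error in Theorem \ref{fixed}(iv) contributes $o(t^{-2/3})$, and we may replace $\lambda'$ by $\sqrt2$. To add the negative frequencies, note that $\sigma_1Z_0=-Z_0$, $\sigma_1Z_{\mp1}=Z_{\pm1}$ and $\sigma_1(0,1)=-(0,1)$. The $a$-component is negligible, and the $b$-component is
\[
\int\Big(-\sqrt2\,iP_0\sin(t\lambda)J_0(\xi r)-\big(P_1e^{i\theta}+P_{-1}e^{-i\theta}\big)\cos(t\lambda)J_1(\xi r)\Big)\zeta_\epsilon(t^{1/3}\xi)\dd\xi.
\]
We insert the asymptotics of $J_0$ and $J_1$. The terms with phase $t\lambda+\xi r$ are $o(t^{-2/3})$, by an integration by parts. Since $w=e^{i\theta}(a+b)/\sqrt2$, \eqref{Pm} leaves us with
\[
ie^{i\theta}\Big(X\cdot e_\theta-\frac M{\sqrt2\,\pi}\Big)\int\frac{\sin(t\lambda-\xi r+\pi/4)}{\sqrt{2\pi\xi r}}\,\zeta_\epsilon(t^{1/3}\xi)\dd\xi.
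\]
For $\xi=t^{-1/3}\eta$ we have $t\lambda-\xi r=\eta^3/(2\sqrt2)-\sigma\eta+o(1)$. The integral is thus
\[
t^{-2/3}\Big((\sqrt2\,t/r)^{1/2}\mathcal A_\epsilon(\sigma)+o(1)\Big).
\]
The factor $(\sqrt2\,t/r)^{1/2}$ can be dropped, because $\mathcal A_\epsilon$ vanishes at infinity. Letting $\epsilon\to0$ proves (iii).

\subsection{$L^2$ estimate: proof of (iv)}
For a bounded Borel function $h$, define $B_hf\in H^{-1}$ by $\la B_hf,\sigma_3g\ra=\int h\dd\mu_{f,g}$. Then $\la\cL B_hf,g\ra=\int\lambda h\dd\mu_{f,g}$. By ellipticity,
\[
\|B_hf\|_{H^1}\lesssim\|B_hf\|_{H^{-1}}+\|\cL B_hf\|_{H^{-1}}\lesssim\|\la\lambda\ra h\|_{L^2(\mu_f)}.
\]
By \eqref{dt}, $e^{-it\cH}f-f=B_hf$ with $h=(e^{-it\lambda}-1)/\lambda$. We split $h$ at $|\lambda|=1$.

The part $|\lambda|>1$ gives an operator bounded on $H^1$, uniformly in $t$. The same holds for its adjoint, since $B_h^*=\sigma_3B_{\overline h}\sigma_3$. By duality and interpolation, it is uniformly bounded on $L^2$.

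For $|\lambda|\le1$, Theorem \ref{fixed}(ii),(iii) and Theorem \ref{high}(i) give
\[
\Big(\sum_m|\widetilde f_m(\lambda)|^2\Big)^{1/2}\lesssim|M|+|X|+\int\min(1,|\lambda|\la x\ra)|f|\dd x.
\]
We conclude by \eqref{density}, Minkowski's inequality, and the bound
\[
\int_0^1\min(t,\lambda^{-1})^2\min(1,\lambda R)^2\lambda\dd\lambda\lesssim\ln(2+\min(t,R)).\qquad\qed
\]

\section{Jost solutions and scattering}\label{jost}

In this section and the next, $m$ is fixed and constants may depend on it.

\subsection{The outgoing solution}
Let $y=\xi r$ and $\tilde\kappa=\kappa/\xi>1$.

\begin{lem}\label{jostlem}
There is $y_0\ge1$ such that, for all $\xi>0$, the equation $T(\lambda)\phi=0$ has a solution on $\{y\ge2y_0\}$ of the form $\phi_+=(2\pi y)^{-1/2}e^{iy}(h_1e_o+h_2e_c)$, with
\[
|(\xi\partial_\xi)^j(y\partial_y)^l(h_1-1)|\lesssim y^{-1},\qquad|(\xi\partial_\xi)^j(y\partial_y)^lh_2|\lesssim(\tilde\kappa y)^{-2},\qquad j,l\le3.
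\]
As $\xi\to\infty$, $\phi_+$ converges in $C^1_{loc}(\dd y)$ to a nonzero multiple of $H^{(1)}_{|m+1|}(y)\,e_o(\infty)$. Finally, $\phi_+$ extends to solutions for complex $\xi$ near $(0,\infty)$ with $\im\xi\ge0$. The extension is continuous in $\xi$ with values in $C^1_{loc}$, and is $O(r^{-1/2}|e^{i\xi r}|)$.
\end{lem}

\begin{proof}
The components of $y^{1/2}\phi$ lie in the kernel of $-\partial_y^2+\operatorname{diag}(-1,\tilde\kappa^2)+U$. Here $U$ is the matrix, in the basis $(e_o,e_c)$, of
\[
y^{-2}\big((m+\sigma_3)^2-\tfrac14\big)-\xi^{-2}q(y/\xi)(2+\sigma_1).
\]
It is $O(y^{-2})$, together with all its derivatives in $\xi\partial_\xi$ and $y\partial_y$. With $U_0=\vartheta(y/y_0)U$, we solve on $[y_0,\infty)$
\begin{align*}
h_1(y)&=1+\int_0^\infty\frac{e^{2iu}-1}{2i}(U_0h)_1(y+u)\dd u,\\
h_2(y)&=-\frac1{2\tilde\kappa}\int_\R e^{-\tilde\kappa|u|+iu}(U_0h)_2(y+u)\dd u.
\end{align*}
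We use the norm $\sum_{l\le3}\sup y^l|\partial_y^lh|$. Derivatives in $y$ fall on $U_0h$. So the two integrals are bounded by $Cy^{-1}\|h\|$ and $C(\tilde\kappa y)^{-2}\|h\|$, together with three derivatives $y\partial_y$. The same bounds hold after applying $(\xi\partial_\xi)^j$ to the integral operators. For $y_0$ large, a Neumann series gives $h$ and the stated estimates.

As $\xi\to\infty$, we have $\tilde\kappa\to1$, the basis $(e_o,e_c)$ converges to an eigenbasis of $\sigma_3$, and $\xi^{-2}q(y/\xi)\lesssim(\xi+y)^{-2}$, with the same bound for its derivatives in $y\partial_y$. The integral operators thus converge in norm to those of the decoupled Bessel equations.

For complex $\xi$, write the equations in the variable $r$, with the cutoff $\vartheta(|\xi|r/y_0)$. The kernels become $(e^{2i\xi u}-1)/(2i\xi)$ and $(2\kappa)^{-1}e^{-\kappa|u|+i\xi u}$. For $\im\xi\ge0$ small, they still define a contraction in the uniform norm, which depends continuously on $\xi$.
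\end{proof}

\subsection{The outgoing problem}
Let $\xi\in[k/2,2k]$, $\varpi=e^{-kr/4}$ and $\vartheta_k=\vartheta(kr/4y_0)$. For $k>1$ we set
\[
\|\phi\|_\cX=\sup\varpi^{-1}|\phi|,\qquad\|F\|_\cY=k^{-2}\sup\varpi^{-1}|F|.
\]
For $k\le1$, let $\gamma(\phi)=\phi_b(1)/(Z_m)_b(1)$ if $|m|\le1$, and $\gamma(\phi)=0$ otherwise. With $(a^1,b^1)=\phi-\gamma(\phi)\chi(kr)Z_m$, we set
\begin{align*}
\|\phi\|_\cX&=|\gamma(\phi)|+\sup\varpi^{-1}\Big(\frac{|a^1|}k+\frac{|b^1|}{\min(1,k\la r\ra)}\Big),\\
\|F\|_\cY&=\sup\varpi^{-1}\Big(\frac{|F_a|}k+\frac{|F_b|}{k^2+k\la r\ra^{-2}}\Big).
\end{align*}
Elements of $\cX$ are taken continuous. Let $\Xi=[T(\lambda),\vartheta_k]\phi_+$, and define
\[
\mathcal T(\xi)(\phi^\circ,c)=T(\lambda)(\phi^\circ+c\,\vartheta_k\phi_+)=T(\lambda)\phi^\circ+c\,\Xi.
\]
Its domain consists of the pairs with $c\in\C$, $\phi^\circ\in\cX$ regular, and $\cL_m\phi^\circ\in\cY$.

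The norms are chosen so that $k\la k\ra\sigma_3:\cX\to\cY$ is bounded uniformly in $k$. By Lemma \ref{jostlem}, $\|(\xi\partial_\xi)^j\Xi\|_\cY\lesssim1$ for $j\le2$. Consequently
\begin{equation}\label{dT}
\|(\xi\partial_\xi)^j\mathcal T(\xi)\|_{\cX\times\C\to\cY}\lesssim1,\qquad j=1,2.
\end{equation}

The Wronskian $r(\phi'\cdot\tilde\phi-\phi\cdot\tilde\phi')$ vanishes at $r=0$ for regular functions, and equals $i/\pi$ for the pair $(\phi_+,\overline{\phi_+})$. If $\mathcal T(\phi^\circ,c)=F$ and $\phi=\phi^\circ+c\,\vartheta_k\phi_+$, Green's formula therefore gives
\begin{equation}\label{flux}
\im\la\phi,F\ra=\frac{|c|^2}{2\pi}.
\end{equation}

\begin{prop}\label{inverse}
The map $\mathcal T(\xi)$ is a bijection onto $\cY$. Its inverse is bounded from $\cY$ to $\cX\times\C$, uniformly in $k$ and $\xi\in[k/2,2k]$.
\end{prop}

\begin{proof}
\underline{Fixed $k$.} If $F=0$, then $c=0$ by \eqref{flux}. Then $\phi$ is a regular multiple of $\phi_c$, so it vanishes by Theorem \ref{noeig}. Hence $\mathcal T$ is injective. In other words, the plane of regular solutions is transversal to the plane spanned by $\phi_+$ and $\phi_c$.

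Given $F\in\cY$, the equation $T(\lambda)\phi=F$ has a regular solution near $0$. Since $\kappa>k/4$, variation of constants gives a solution which is $O(\varpi)$ near infinity. By transversality, the two can be matched after adding homogeneous solutions from the two planes. So $\mathcal T$ is onto. The inverse is bounded by the closed graph theorem, and is continuous in $\xi$ by \eqref{dT}.

\step{The limit $k\to\infty$.} In the variable $kr$, the spaces for $\phi^\circ$ and $k^{-2}F$ do not depend on $k$. Let $\eta=\xi/k$. Up to an operator of norm $o(1)$ on $\cX\times\C$, $k^{-2}\mathcal T$ is the analogous map for
\[
-\Delta_r+(m+\sigma_3)^2r^{-2}-\eta^2\sigma_3.
\]
This operator is diagonal. Its regular solutions are $J_{|m+1|}(\eta r)$ and $I_{|m-1|}(\eta r)$, and its outgoing solutions are $H^{(1)}_{|m+1|}(\eta r)$ and $K_{|m-1|}(\eta r)$. The two planes are transversal, so the limit is invertible, uniformly for $\eta\in[\frac12,2]$. The bound is therefore uniform for large $k$.

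\step{The limit $k\to0$} is treated in Section \ref{uniform}.
\end{proof}

\subsection{Proof of Theorem \ref{fixed}(i)--(iii)}
Define
\begin{equation}\label{psi}
\psi_m=\vartheta_k\big(\overline{\phi_+}+S\phi_+\big)+\psi^\circ,\qquad(\psi^\circ,S)=-\mathcal T(\xi)^{-1}\overline\Xi.
\end{equation}
This is a bounded solution, and $|S|=1$ by the constancy of the Wronskian. Any other bounded solution differs from a multiple of $\psi_m$ by an element of $\ker\mathcal T=\{0\}$. In particular $\psi_m$ does not depend on $k$, and $\overline{\psi_m}=\overline S\psi_m$, so $\psi_m$ is real up to a phase.

By Proposition \ref{inverse} and \eqref{dT},
\begin{equation}\label{psibd}
\|(\xi\partial_\xi)^j\psi^\circ\|_\cX+|(\xi\partial_\xi)^jS|\lesssim1,\qquad j\le2.
\end{equation}
Thus $\psi^\circ$ is a $k$-wave with offset $r$, thanks to the weight $\varpi$. With Lemma \ref{jostlem}, this gives (ii).

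For (iii), take $\gamma_m=\gamma(\psi_m)$. If $kr\le1$, the claim follows from \eqref{psibd} and the definition of $\cX$. If $kr\ge1$, it follows from (ii).

For (i), note that $\Xi$, and hence $\mathcal T$, extends continuously to $\im z\ge0$ small. The extension remains invertible, and the solution $\phi=\phi^\circ+c\,\vartheta_k\phi_+$ decays exponentially if $\im z>0$. For real $z$, Green's formula gives $\int F\cdot\psi_m\,r\dd r=-ic/\pi$. Combining this with \eqref{flux} proves (i). \qed

\section{Generalized eigenfunctions in the zero frequency limit}\label{zero}

\subsection{Inverting $\cL_m$}
Let
\[
\|\phi\|_{\cX_0}=\sup\Big(|a|+\frac{|b|}{\la r\ra}\Big),\qquad\|F\|_{\cY_0}=\|F_a\|_{L^\infty}+\|F_b\|_{L^\infty(0,1)}+\int_0^\infty|F_b|\dd r.
\]

\begin{lem}\label{zerolem}
If $\phi\in\cX_0$ is regular, then $\|\phi-\gamma(\phi)Z_m\|_{\cX_0}\lesssim\|\cL_m\phi\|_{\cY_0}$.
\end{lem}

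\begin{proof}
\underline{Step 1: the exterior estimate.} Let $F=\cL_m\phi$. For $r\ge R\gg1$, \eqref{ab} becomes
\begin{equation}\label{ext}
\begin{split}
(-\Delta_r+2)a&=F_a+O(r^{-2})(|a|+|b|),\\
(-\Delta_r+m^2r^{-2})b&=F_b+O(r^{-2})a+O(r^{-4})b.
\end{split}
\end{equation}
The error terms are $O(R^{-1}\|\phi\|_{\cX_0})$, in $L^\infty(R,\infty)$ and $L^1((R,\infty),\dd r)$ respectively. We bound $a$ by the maximum principle. For $b$ we use variation of constants: starting from $R$ if $|m|\le1$, and with the Green function $\frac1{2|m|}\min(r/r',r'/r)^{|m|}$ if $|m|\ge2$. In the latter case the growth condition excludes $r^{|m|}$. In all cases, the kernel with respect to $\dd r'$ is $O(r)$. Fixing $R$ large, we get
\begin{equation}\label{peetre}
\|\phi\|_{\cX_0}\lesssim\|\cL_m\phi\|_{\cY_0}+\sup_{r\le R+1}|\phi|.
\end{equation}

\step{Step 2: the kernel.} Let $F=0$. By \eqref{ext} and the maximum principle, $a,a'=O(r^{-1})$. The right side of the equation for $b$ is then $O(r^{-3})$. Hence
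\[
b=c_+b_++O(1),\qquad b'=c_+b_+'+o(1/r),
\]
where $b_+=r^{|m|}$ if $m\ne0$ and $b_+=\ln r$ if $m=0$. If $|m|\ge2$, then $c_+=0$ because $\phi\in\cX_0$. If $|m|\le1$, the Wronskian of $\phi$ and $Z_m$ vanishes identically, while its limit at infinity is $c_+$ or $-2mc_+$. So again $c_+=0$. Thus $\phi$ is bounded, and is a multiple of $Z_m$ by Proposition \ref{nondeg}.

\step{Step 3: compactness.} If the lemma fails, there are $\phi_n$ with $\gamma(\phi_n)=0$, $\|\phi_n\|_{\cX_0}=1$ and $\cL_m\phi_n\to0$ in $\cY_0$. By elliptic regularity a subsequence converges locally uniformly, and by \eqref{peetre} it converges in $\cX_0$. The limit is a nonzero multiple of $Z_m$ on which $\gamma$ vanishes, which is absurd.
\end{proof}

\subsection{End of the proof of Proposition \ref{inverse}}\label{uniform}
Let $k$ be small, $\mathcal T(\phi^\circ,c)=F$, and $\phi=\phi^\circ+c\,\vartheta_k\phi_+$. Set
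\[
\mathcal N=\|\phi^\circ\|_\cX+|c|,\qquad\mathcal D=\|F\|_\cY+|c|+k\mathcal N.
\]
We fix a small $\delta>0$ below, and then take $k$ small in terms of $\delta$.

\step{Step 1: the flux.} We have $|\phi_b|\lesssim\mathcal N$. Since $\varphi=O(k)$ and $h_2=O(k^2)$, we also have $|\phi_a|\lesssim(k+\la r\ra^{-3})\mathcal N$. Hence \eqref{flux} gives
\begin{equation}\label{cbd}
|c|^2\lesssim\|F\|_\cY\,\mathcal N.
\end{equation}

\step{Step 2: the region $kr\ge\delta$.} In this step constants depend on $\delta$. Write $\phi^\circ=pe_o+se_c$. For $kr\ge\delta/2$ we have $|p|\lesssim\mathcal N\varpi$ and $|s|\lesssim k\mathcal N\varpi$. The equation $T(\lambda)\phi^\circ=F-c\,\Xi$, in the form \eqref{ps}, gives there
\[
(\Delta_r+\xi^2)p=O(r^{-2})p+O(k^2\mathcal D\varpi),\qquad(-\Delta_r+\kappa^2)s=O(k\mathcal D\varpi).
\]
We integrate the equation for $r^{1/2}p$ from infinity, where $p$ decays exponentially. Gronwall's inequality yields $|p|+|p'|/k\lesssim\mathcal D\varpi$.

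For $s$ we use the maximum principle, with the barrier $C\big(k\mathcal D\varpi+k\mathcal Ne^{-(r-\delta/2k)}\big)$. It yields $|s|\lesssim k\mathcal D\varpi$ for $kr\ge3\delta/4$. The equation then gives the same bound for $s'$ when $kr\ge\delta$. Altogether,
\begin{equation}\label{outer}
k^{-1}\big(|\phi^\circ_a|+|\partial_r\phi^\circ_a|+|\partial_r\phi_b^\circ|\big)+|\phi_b^\circ|\lesssim_\delta\mathcal D\varpi\qquad\text{for }kr\ge\delta.
\end{equation}

\step{Step 3: the region $kr\le2\delta$.} Here $\phi=\phi^\circ$. Let $R=2\delta/k$ and $\phi^\flat=\chi(kr/\delta)\phi$. By \eqref{outer},
\[
\cL_m\phi^\flat=\lambda\sigma_3\phi^\flat+F^\flat,\qquad\|F^\flat\|_{\cY_0}\le C_\delta k\mathcal D.
\]
Write $\phi^\flat=\gamma Z_m+\phi^1$ with $\gamma=\gamma(\phi)$, and let $n=\|\phi^1\|_{\cX_0}/k$. With constants independent of $\delta$,
\begin{equation}\label{small}
\|\lambda\mathbf1_{r<R}\,\sigma_3\phi^1\|_{\cY_0}\lesssim k\delta n,\qquad\|\lambda\sigma_3Z_m\|_{\cY_0}\lesssim k.
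\end{equation}
Lemma \ref{zerolem} thus gives $n\lesssim\delta n+|\gamma|+C_\delta\mathcal D$.

We claim that $|\gamma|\lesssim\delta n+C_\delta\mathcal D$. There is nothing to prove if $|m|\ge2$. If $m=0$, evaluate $\phi_b^\flat$ at $r=R$, where it vanishes. If $m=\pm1$, the identity $\la\cL_m\phi^\flat,Z_m\ra=0$ reads
\[
\lambda\gamma\la\mathbf1_{r<R}\,\sigma_3Z_m,Z_m\ra=-\la\lambda\mathbf1_{r<R}\,\sigma_3\phi^1+F^\flat,Z_m\ra.
\]
The bracket on the left tends to $-m$ as $k\to0$. On the right, use $|\la\,\cdot\,,Z_m\ra|\lesssim\|\cdot\|_{\cY_0}$ and \eqref{small}. The claim follows.

We now fix $\delta$ small, and obtain $n+|\gamma|\lesssim\mathcal D$. Together with \eqref{outer}, this gives
\[
\mathcal N\lesssim\|F\|_\cY+|c|+k\mathcal N.
\]
By \eqref{cbd}, $\mathcal N\lesssim\|F\|_\cY$ for $k$ small. \qed

\subsection{Proof of Theorem \ref{fixed}(iv)}
Write $\psi_m=pe_o+se_c$ and let $\xi\to0$. The function $p$ is bounded. When $y=\xi r$ stays in a compact subset of $(0,\infty)$, we have $s=O(\xi)$ by \eqref{psi} and \eqref{psibd}, and $\partial_rs=O(\xi)$ by the equation. Since $\mathcal V_{11}=O(r^{-4}+\xi^2r^{-2})$, \eqref{ps} gives there
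\[
(-\Delta_y+m^2y^{-2}-1)p=O(\xi).
\]
Any limit point of $p$ in $C^1_{loc}(\dd y)$ is thus a bounded solution of Bessel's equation. By \eqref{psi}, its incoming part is $(2\pi y)^{-1/2}e^{-iy}$. Hence
\[
p\to\upsilon J_{|m|}(y),\qquad S\to\upsilon^2,\qquad\text{where }\upsilon=e^{-i(2|m|+1)\pi/4}.
\]
The remainder in \eqref{psi} is $O(y^{-3/2})$ uniformly in $\xi$. So it suffices to show that $\gamma_m\to c_m\upsilon$. Let $\delta>0$ be arbitrary and small, and $R=\delta/\xi$.

If $m=0$, evaluating (iii) at $r=R$ gives $\gamma_0=\upsilon J_0(\delta)+O(\delta)+o(1)$.

If $m=\pm1$, Green's formula gives
\[
\lambda\int_0^R\sigma_3\psi_m\cdot Z_m\,r\dd r=-R\big(\psi_m'\cdot Z_m-\psi_m\cdot Z_m'\big)(R).
\]
By \eqref{psibd}, the left side is $\sqrt2\,\xi\big(-m\gamma_m+O(\delta)+o(1)\big)$. The right side is
\[
m\xi\upsilon\big(J_1'(\delta)+J_1(\delta)/\delta+o(1)\big)=m\xi\upsilon\big(J_0(\delta)+o(1)\big).
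\]
In both cases, we conclude by letting $\delta\to0$. \qed

\section{Generalized eigenfunctions for large angular momentum}\label{large}

We prove Theorem \ref{high}. Fix $k$, take $kr$ as the new radial variable, still called $r$, and let $\eta=\xi/k$. After division by $k^2$, the operator \eqref{ps} keeps its form, with $\xi,\kappa,q$ replaced by
\[
\eta,\qquad\kappa_k=\kappa/k\ge\eta,\qquad q_k=k^{-2}q(r/k)\lesssim(k+r)^{-2}.
\]
Every function of $\eta$ is tacitly multiplied by a fixed cutoff, equal to $1$ on $[\frac12,2]$ and supported in $(\frac14,4)$. This does not affect identities on $[\frac12,2]$. All constants are independent of $k$.

Let $D=-i\partial_\theta$. For a function $g$ of $(\eta,\theta)$, put $|g|_\ell=\frac1{2\pi}\int\|g(\cdot,\theta)\|_\ell\dd\theta$. For $r,z>0$, let $r_<$ and $r_>$ be their minimum and maximum, and set
\[
\omega(r)=\min(1,r),\qquad\Lambda=\Big(\frac{\omega(r_<)}{\omega(r_>)}\Big)^2,\qquad\varsigma=1+\frac{\omega(r+z)}{|r-z|}.
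\]

\subsection{The model kernels}
With $\nu=|m+\alpha|$, we consider the following functions of $(r,z,\theta)$:
\begin{gather*}
G=\frac{i\pi}2\sum_{|m|\ge4}J_\nu(\eta r_<)H^{(1)}_\nu(\eta r_>)e^{im\theta},\qquad E^0=\sum_{|m|\ge4}J_\nu(\eta r)J_\nu(\eta z)e^{im\theta},\\
G^c=\sum_{|m|\ge4}I_{|m|}(\kappa_kr_<)K_{|m|}(\kappa_kr_>)e^{im\theta}.
\end{gather*}
The Fourier coefficients of $G$ and $G^c$ are Green functions for the diagonal part of \eqref{ps}.

\begin{lem}\label{kernels}
For $\ell\in\{0,\frac12\}$, $j\in\{0,1\}$ and $r\ne z$,
\begin{align}
|D^jG|_\ell&\lesssim\Lambda\,\varsigma^{1/4}\la z\ra^j\la r+z\ra^{\ell-1/2},\label{G}\\
|D^jG^c|_{1/2}&\lesssim\Lambda\,\varsigma^{1/4}e^{-|r-z|/20},\qquad|D^2G^c|_{1/2}\lesssim\Lambda\,\varsigma\,\la z\ra e^{-|r-z|/20},\label{Gc}\\
\sup_\theta\|E^0\|_\ell&\lesssim\omega(r)^2\omega(z)^2\la r-z\ra^{\ell-1/2}.\label{E0}
\end{align}
\end{lem}

\begin{proof}
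Let $d=(r^2+z^2-2rzc)^{1/2}$ for $c\le1$. By \eqref{addition}, each kernel equals $\mathcal S\Theta$ with $\Theta(c)=g(d)$, in the notation of Lemma \ref{sum}. The function $g(d)$ is $\frac{i\pi}2H_0^{(1)}(\eta d)$ for $G$, and $J_0(\eta d)$ for $E^0$. For $G^c$ it is $K_0(\kappa_kd)$, and $\alpha$ is replaced by $0$. Note that $\partial_c=-rz\,d^{-1}\partial_d$.

The standard bounds on Bessel functions give, for $j=1,2$,
\begin{align*}
G:\quad&\|g\|_\ell\lesssim\la d\ra^{\ell-1/2}\big(1+|\ln\omega(d)|\big),\qquad\|\partial_d^jg\|_\ell\lesssim\la d\ra^{\ell-1/2}\omega(d)^{-j};\\
G^c:\quad&\|\partial_d^jg\|_{1/2}\lesssim e^{-d/8}\omega(d)^{-j};\\
E^0:\quad&\|g\|_\ell\lesssim\la d\ra^{\ell-1/2},\qquad\|(d^{-1}\partial_d)^2g\|_\ell\lesssim\la d\ra^{\ell-5/2}.
\end{align*}

\step{Proof of \eqref{E0}.} If $r_<\ge1$, use Lemma \ref{sum}(ii) and $d\ge|r-z|$. If $r_<\le1$, first subtract $\Theta(0)+c\,\Theta'(0)$, which is allowed by Lemma \ref{sum}(i). Since $\la d\ra\gtrsim\la r_>\ra$, the remainder has norm $O(c^2(rz)^2\la r_>\ra^{\ell-5/2})$, and Lemma \ref{sum}(ii) concludes.

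\step{Proof of \eqref{G} and \eqref{Gc} when $r_<\le\omega(r_>)/2$.} Here $d\ge r_>/2$ for all $c\le1$. So $\sup_c\|\Theta''\|_\ell$ is $O(\Lambda\la r_>\ra^{\ell-1/2})$ for $G$, and $O(\Lambda e^{-r_>/16})$ for $G^c$. We subtract $c\,\Theta'(0)$ and apply Lemma \ref{sum}(iii). For $D^2G^c$, recall that $G^c$ is $\Theta(\cos\theta)-\cos\theta\,\Theta'(0)$ with seven harmonics removed, and differentiate twice.

\step{Proof of \eqref{G} and \eqref{Gc} when $r_<>\omega(r_>)/2$.} Now $\Lambda\sim1$. For $G$,
\[
\int_{-1}^1\|\Theta'\|_\ell\dd c=\int_{|r-z|}^{r+z}\|\partial_dg\|_\ell\dd d\lesssim r_<\la r+z\ra^{\ell-1/2}+\mathbf1_{|r-z|\le1}\ln\varsigma.
\]
For $c\le-1$ we have $d\ge r+z$, so $\|\Theta'\|_\ell\lesssim\la r_<\ra\la r+z\ra^{\ell-1/2}$. Lemma \ref{sum}(iii) gives \eqref{G} for $j=1$, and also for $j=0$ if $r_<\le1$. If $j=0$ and $r_<\ge1$, use instead Lemma \ref{sum}(ii) and the inequality $d\ge(r+z)|\sin(\zeta/2)|$ for $c=\cos\zeta$.

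The first bound in \eqref{Gc} follows from Lemma \ref{sum}(iii) in the same way. For the second, take $c=\cos\theta$ with $|\theta|\le\pi$. Then
\[
|\partial_\theta d|\le\sqrt{rz},\qquad|\partial_\theta^2d|\le2rz/d,\qquad d\gtrsim|r-z|+\sqrt{rz}\,|\theta|.
\]
Therefore
\[
|D^2G^c|_{1/2}\lesssim\int rz\,\omega(d)^{-2}e^{-d/8}\dd\theta\lesssim\frac{\sqrt{rz}}{\omega(|r-z|)}e^{-|r-z|/16},
\]
which is enough.
\end{proof}

\subsection{Convergence of the Born series}
Let $\mathcal R_N$ be the Fourier multiplier in $\theta$ with symbol $\vartheta(2|m|/N)$. It is the identity on the harmonics $|m|\ge N$. The kernel of $1-\mathcal R_N$ has mass $1$, bounded $L^1$ norm, and first moment $O(1/N)$. Hence
\begin{equation}\label{gain}
|\mathcal R_Ng|_\ell\lesssim\min\big(|g|_\ell,N^{-1}|Dg|_\ell\big)\le N^{-1/8}|g|_\ell^{7/8}|Dg|_\ell^{1/8}.
\end{equation}
Define
\[
\mathcal K(r,z)=\mathcal R_N\operatorname{diag}(G,G^c)(r,z)\,\mathcal V(z),
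\]
where the factor $m$ in $\mathcal V$ is replaced by $D$ acting on $G$ or $G^c$. The coefficients of $\mathcal V(z)$ are $O(z^{-2})$ in $C^2(\dd\eta)$, and $\mathcal V_{11}$ contains no $D$. By Lemma \ref{kernels} and \eqref{gain},
\begin{align*}
|\mathcal K_{11}|_\ell&\lesssim N^{-1/8}\Lambda\,\varsigma^{1/4}z^{-2}\la z\ra^{1/8}\la r+z\ra^{\ell-1/2},\\
|\mathcal K_{12}|_\ell&\lesssim\Lambda\,\varsigma^{1/4}z^{-2}\la z\ra\la r+z\ra^{\ell-1/2},\\
|\mathcal K_{21}|_\ell+|\mathcal K_{22}|_\ell&\lesssim N^{-1/8}\Lambda\,\varsigma^{1/2}z^{-2}\la z\ra^{1/8}e^{-|r-z|/20}.
\end{align*}
If $k>1$, then $\beta\lesssim k^{-2}$ and $q_k\lesssim k^{-1/8}z^{-2}\la z\ra^{1/8}$. So the bounds on the first column of $\mathcal K$ also hold with an extra factor $k^{-1/8}\la z\ra^{1/8}$.

We introduce the weights
\[
\omega_1(r)=\omega(r)^{3/2},\qquad\omega_2(r)=N^{-1/16}\omega(r)^{3/2}\la r\ra^{-3/4}.
\]
The previous bounds imply
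\begin{equation}\label{weighted}
\omega_i(r)^{-1}|\mathcal K_{ij}(r,z)|_\ell\,\omega_j(z)\lesssim N^{-1/16}\,\Gamma_i^\ell(r,z),
\end{equation}
with an extra factor $k^{-1/8}$ if $j=1$ and $k>1$. Here
\[
\Gamma_1^\ell=\Lambda^{1/4}\varsigma^{1/2}z^{-2}\la z\ra^{1/4}\la r+z\ra^{\ell-1/2},\qquad\Gamma_2^\ell=\Lambda^{1/4}\varsigma^{1/2}z^{-2}\la z\ra e^{-|r-z|/30}.
\]

\begin{lem}\label{schur}
If $\ell,\ell'\in\{0,\frac12\}$ and $\ell+\ell'\le\frac12$, then for $i=1,2$,
\[
\int_0^\infty\Gamma_i^\ell(r,z)\la z-r'\ra^{\ell'-1/2}z\dd z\lesssim\la r-r'\ra^{\ell+\ell'-1/2}.
\]
\end{lem}

\begin{proof}
We have $\int_0^1\Lambda^{1/4}\varsigma^{1/2}\dd z/z\lesssim1$, uniformly in $r$. So the region $z\le1$ contributes $O(\la r\ra^{\ell-1/2}\la r'\ra^{\ell'-1/2})$, which suffices.

For $z\ge1$, the factor $\varsigma^{1/2}$ has bounded averages on unit intervals and can be ignored. If $i=2$, the exponential factor then gives the result. If $i=1$, we must bound
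\[
\int_1^\infty z^{-3/4}\la r+z\ra^{\ell-1/2}\la z-r'\ra^{\ell'-1/2}\dd z.
\]
We use the two inequalities
\[
\int_1^\infty z^{-3/4}\la z-r'\ra^{-1/2}\dd z\lesssim1,\qquad\int_1^\infty z^{-5/4}\la z-r'\ra^{-1/2}\dd z\lesssim\la r'\ra^{-1/2}.
\]
The first settles the case $\ell=\frac12$, and the case $\ell'=\frac12$ is immediate. If $\ell=\ell'=0$, they give the bound $\min(\la r\ra^{-1/2},\la r'\ra^{-1/2})\lesssim\la r-r'\ra^{-1/2}$.
\end{proof}

Let $\mathcal Z$ be the Banach space of matrix kernels $E(r,r',\theta)$ with norm
\[
\max_{i,j,\ell}\ \sup_{r,r',\theta}\ \frac{\|E_{ij}(r,r',\theta)\|_\ell}{\omega_i(r)\,\omega_j(r')\la r-r'\ra^{\ell-1/2}}.
\]
We let $\mathcal K$ act by $\mathcal KE(r,r')=\int_0^\infty\mathcal K(r,z)*E(z,r')\,z\dd z$, where $*$ is convolution for the measure $\dd\theta/2\pi$. By \eqref{algebra}, \eqref{weighted} and Lemma \ref{schur}, its norm on $\mathcal Z$ is $O(N^{-1/16})$. We fix $N$ so that this norm is at most $\frac12$.

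The map $E\mapsto E^\dagger(r,r',\theta)=E(r',r,-\theta)^*$ is an isometry of $\mathcal Z$. We identify $E^0$ with $\operatorname{diag}(E^0,0)$. By \eqref{E0} it is bounded in $\mathcal Z$, and $(E^0)^\dagger=E^0$. Define
\[
E=(1+\mathcal K)^{-1}\big[(1+\mathcal K)^{-1}E^0\big]^\dagger.
\]
Then $\|E\|_{\mathcal Z}\lesssim1$. Since $\mathcal KE^0$ involves only the first column of $\mathcal K$, we also have $\|E-E^0\|_{\mathcal Z}\lesssim k^{-1/8}$ for $k>1$.

\subsection{End of the proof of Theorem \ref{high}}
Fix $\eta\in[\frac12,2]$ and $|m|\ge N$, and let $\mathcal K_m$ be the $m$-th Fourier coefficient of $\mathcal K$. By \eqref{weighted} and Lemma \ref{schur} with $(\ell,\ell')=(0,\frac12)$, and enlarging $N$ once and for all if necessary, the series
\[
\phi=\sum_{n\ge0}(-\mathcal K_m)^n\big(J_\nu(\eta\,\cdot),0\big)
\]
converges in $\omega_1L^\infty\times\omega_2L^\infty$. The $m$-th Fourier coefficient of $E$ is $\phi(r)\phi(r')^*$.

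The function $\phi$ is bounded and solves $T(\lambda)\phi=0$, so it is a multiple of $\psi_m$. Since $\mathcal V\phi=O(r^{-2})$, its first component is
\[
J_\nu(\eta r)+CH^{(1)}_\nu(\eta r)+O(r^{-1})\qquad\text{as }r\to\infty,
\]
for some constant $C$. Its incoming amplitude is thus that of $J_\nu$, whose modulus is $(2\pi\eta r)^{-1/2}$. Hence $\phi\phi^*=\psi_m\psi_m^*$.

We obtain $E_k$ from $E$ by returning to the original variables and basis. The change of basis is bounded in $C^2(\dd\eta)$, so (i) and the bound on $E_k^1$ follow from the bounds in $\mathcal Z$.

Finally, Lemma \ref{sum}(ii) writes $E_k^0$ as a superposition of the functions $J_0(\xi d)\,e_oe_o^\top$. In the original variables, the distances $d$ do not depend on $k$. The coefficients, together with two derivatives $\xi\partial_\xi$, are dominated by a measure of bounded mass which does not depend on $k$ either. This proves (ii). \qed

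\appendix

\section{Sums of Bessel functions}\label{bessel}

For a function $\Theta$ on $(-\infty,1]$, let
\[
\mathcal M_\nu[\Theta]=\frac1\pi\int_0^\pi\Theta(\cos\zeta)\cos(\nu\zeta)\dd\zeta-\frac{\sin\pi\nu}\pi\int_0^\infty\Theta(-\cosh u)e^{-\nu u}\dd u.
\]
Schl\"afli's formula \cite[\S6.22]{Watson} states that $I_\nu(x)=\mathcal M_\nu[c\mapsto e^{xc}]$. The heat kernel of $-\Delta_r+\nu^2/r^2$ is $\frac1{2t}e^{-(r^2+z^2)/4t}I_\nu(rz/2t)$ by Weber's formula \cite[\S13.31]{Watson}. It thus equals $\mathcal M_\nu[\frac1{2t}e^{-d^2/4t}]$, where $d^2=r^2+z^2-2rzc$. Take the Laplace transform in $t$, continue analytically to $\kappa=-i\eta$, and then take real parts. This gives the classical identities
\begin{equation}\label{addition}
\begin{gathered}
I_\nu(\kappa r_<)K_\nu(\kappa r_>)=\mathcal M_\nu[K_0(\kappa d)],\\
J_\nu(\eta r_<)H^{(1)}_\nu(\eta r_>)=\mathcal M_\nu[H^{(1)}_0(\eta d)],\qquad J_\nu(\eta r)J_\nu(\eta z)=\mathcal M_\nu[J_0(\eta d)].
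\end{gathered}
\end{equation}

In the next lemma, $\alpha\in[0,1)$ is either $0$ or the function of $\eta$ used in Section \ref{large}. The function $\Theta$ is $C^2$, with values in functions of $\eta$, and grows at most quadratically.

\begin{lem}\label{sum}
Let $\mathcal S\Theta(\theta)=\sum_{|m|\ge4}\mathcal M_{|m+\alpha|}[\Theta]\,e^{im\theta}$.
\begin{itemize}
\item[(i)] $\mathcal S$ vanishes on affine functions of $c$.
\item[(ii)] For $|\theta|<\pi$,
\[
\mathcal S\Theta=e^{-i\alpha\theta}\Theta(\cos\theta)+\int_0^\pi b_1\,\Theta(\cos\zeta)\dd\zeta+\int_0^\infty b_2\,\Theta(-\cosh u)\dd u.
\]
For $j\le2$, uniformly in $\theta$, we have $|\partial_\alpha^jb_1|\lesssim1$ and $\int_0^\infty e^{2u}\sup_\alpha|\partial_\alpha^jb_2|\dd u\lesssim1$.
\item[(iii)] The following bound holds, the last term being absent if $\alpha=0$:
\[
|\mathcal S\Theta|_\ell+|D\mathcal S\Theta|_\ell\lesssim\int_{-1}^1\|\Theta'\|_\ell\dd c+\sup_{c\le-1}\frac{\|\Theta'(c)\|_\ell}{|c|}.
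\]
\end{itemize}
\end{lem}

\begin{proof}
An integration by parts, in which the boundary terms cancel, gives
\begin{equation}\label{ibp}
\nu\mathcal M_\nu[\Theta]=-\frac1\pi\int_0^\pi\partial_\zeta[\Theta(\cos\zeta)]\sin(\nu\zeta)\dd\zeta-\frac{\sin\pi\nu}\pi\int_0^\infty\partial_u[\Theta(-\cosh u)]e^{-\nu u}\dd u.
\end{equation}
The right side equals $\frac12(\mathcal M_{\nu-1}-\mathcal M_{\nu+1})[\Theta']$. Since $\nu\ge3$, this proves (i).

\step{Proof of (ii).} The first integral in $\mathcal M_{|m+\alpha|}$ is the $m$-th Fourier coefficient of $e^{-i\alpha\theta}\Theta(\cos\theta)$ on $(-\pi,\pi)$. Removing the harmonics $|m|\le3$ produces $b_1$.

For the second integral, let $\theta'\in(-\pi,\pi]$ be congruent to $\theta+\pi$. Summing two geometric series gives
\[
b_2=-\frac{\sin\pi\alpha}\pi\big(e^{-\alpha u}\mathsf g-e^{\alpha u}\overline{\mathsf g}\big),\qquad\mathsf g=\frac{e^{4(i\theta'-u)}}{1-e^{i\theta'-u}}.
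\]
For $u\ge1$, $|\partial_\alpha^jb_2|\lesssim u^2e^{-3u}$. For $u\le1$ we have $\mathsf g=(u-i\theta')^{-1}+O(1)$, and the real parts cancel up to $O(1)$. So $|\partial_\alpha^jb_2|\lesssim1+|\theta'|/(u^2+\theta'^2)$, whose integral in $u$ is bounded.

\step{Proof of (iii).} By \eqref{ibp}, $(D+\alpha)\mathcal S\Theta$ is the projection on $|m|\ge4$ of $e^{-i\alpha\theta}D[\Theta(\cos\theta)]$, minus
\[
\frac{\sin\pi\alpha}\pi\int_0^\infty\partial_u[\Theta(-\cosh u)]\big(e^{-\alpha u}\mathsf g+e^{\alpha u}\overline{\mathsf g}\big)\dd u.
\]
Since $\int|\mathsf g|\dd\theta\lesssim(1+|\ln u|)e^{-4u}$, the norm $|(D+\alpha)\mathcal S\Theta|_\ell$ obeys the stated bound. Finally, $(m+\alpha)^{-1}=m^{-1}+O(m^{-2})$, and its derivatives in $\alpha$ are $O(m^{-2})$. Hence $(D+\alpha)^{-1}$ is bounded for $|\cdot|_\ell$ on the harmonics $|m|\ge4$, and (iii) follows.
\end{proof}

\begin{thebibliography}{99}

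\bibitem{BG} M.~Beceanu and M.~Goldberg. Schr\"odinger dispersive estimates for a scaling-critical class of potentials. \emph{Comm. Math. Phys.}, 314, 2012.

\bibitem{CL} E.~A.~Coddington and N.~Levinson. \emph{Theory of Ordinary Differential Equations}. McGraw-Hill, 1955.

\bibitem{CGP} C.~Collot, P.~Germain, and E.~Pacherie. Estimates for the Gross-Pitaevskii equation linearized around a vortex. arXiv:2503.02953.

\bibitem{CGP2} C.~Collot, P.~Germain, and E.~Pacherie. Absence of embedded spectrum for nonlinear Schr\"odinger equations linearized around one dimensional ground states. arXiv:2503.02957.

\bibitem{dPFK} M.~del Pino, P.~Felmer, and M.~Kowalczyk. Minimality and nondegeneracy of degree-one Ginzburg-Landau vortex as a Hardy's type inequality. \emph{Int. Math. Res. Not.}, 2004.

\bibitem{FFFP} L.~Fanelli, V.~Felli, M.~A.~Fontelos, and A.~Primo. Time decay of scaling critical electromagnetic Schr\"odinger flows. \emph{Comm. Math. Phys.}, 324, 2013.

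\bibitem{GYZZ} X.~Gao, Z.~Yin, J.~Zhang, and J.~Zheng. Decay and Strichartz estimates in critical electromagnetic fields. arXiv:2003.03086.

\bibitem{GS} M.~Goldberg and W.~Schlag. Dispersive estimates for Schr\"odinger operators in dimensions one and three. \emph{Comm. Math. Phys.}, 251, 2004.

\bibitem{GPS} P.~Gravejat, E.~Pacherie, and D.~Smets. On the stability of the Ginzburg-Landau vortex. \emph{Proc. Lond. Math. Soc.}, 125, 2022.

\bibitem{GNT} S.~Gustafson, K.~Nakanishi, and T.-P.~Tsai. Global dispersive solutions for the Gross-Pitaevskii equation in two and three dimensions. \emph{Ann. Henri Poincar\'e}, 8, 2007.

\bibitem{HH} R.-M.~Herv\'e and M.~Herv\'e. \'Etude qualitative des solutions r\'eelles d'une \'equation diff\'erentielle li\'ee \`a l'\'equation de Ginzburg-Landau. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 11, 1994.

\bibitem{LPPSS} J.~L\"uhrmann, J.~M.~Palacios, F.~Pusateri, W.~Schlag, and S.~Shahshahani. Asymptotic stability of the degree-one vortex in the abelian Yang-Mills-Higgs model. arXiv:2608.10610.

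\bibitem{LSS} J.~L\"uhrmann, W.~Schlag, and S.~Shahshahani. On the Gross-Pitaevskii evolution linearized around the degree-one vortex. arXiv:2503.07345.

\bibitem{Mir} P.~Mironescu. On the stability of radial solutions of the Ginzburg-Landau equation. \emph{J. Funct. Anal.}, 130, 1995.

\bibitem{PR} F.~Pacard and T.~Rivi\`ere. \emph{Linear and Nonlinear Aspects of Vortices}. Birkh\"auser, 2000. Chapter 3.

\bibitem{PP} J.~M.~Palacios and F.~Pusateri. Linearized dynamic stability for vortices of Ginzburg-Landau evolutions. arXiv:2409.04393.

\bibitem{Schlag} W.~Schlag. Dispersive estimates for Schr\"odinger operators in dimension two. \emph{Comm. Math. Phys.}, 257, 2005.

\bibitem{Sonin} E.~B.~Sonin. Magnus force in superfluids and superconductors. \emph{Phys. Rev. B}, 55, 1997.

\bibitem{Watson} G.~N.~Watson. \emph{A Treatise on the Theory of Bessel Functions}. Cambridge University Press, second edition, 1944.

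\bibitem{WX} M.~I.~Weinstein and J.~Xin. Dynamic stability of vortex solutions of Ginzburg-Landau and nonlinear Schr\"odinger equations. \emph{Comm. Math. Phys.}, 180, 1996.

\end{thebibliography}

\end{document}
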